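\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\F}{\mathbb F}
\newcommand{\SH}{\mathbf{SH}}\newcommand{\DM}{\mathbf{DM}}
\newcommand{\veff}{\mathrm{veff}}\newcommand{\tM}{\widetilde M}
\newcommand{\Map}{\operatorname{Map}}\newcommand{\Tot}{\operatorname{Tot}}
\newcommand{\Spec}{\operatorname{Spec}}\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\cO}{\mathcal O}\newcommand{\cN}{\mathcal N}\newcommand{\cB}{\mathcal B}
\newcommand{\cR}{\mathcal R}\newcommand{\cU}{\mathcal U}

\title{\bf Algebraic and Real vector bundles\\ on real cellular varieties}
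\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove the real form of the Asok--Fasel--Hopkins conjecture: on a smooth affine cellular variety over $\R$, algebraic vector bundles of every rank are classified by Real topological vector bundles. The proof bounds the unstable slices of $BGL_r$ and uses real points to describe the failure of its slice tower to converge.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background and motivation}
Let $X$ be a smooth variety over $\R$ and let $G=\mathrm{Gal}(\C/\R)$. An algebraic vector bundle on $X$ has an underlying Real vector bundle in the sense of Atiyah \cite{Ati}, that is, a complex vector bundle on $X(\C)$ with an antilinear involution covering conjugation. More generally, there is a map
\begin{equation}\label{eq:main}
[X,BGL_r]_{\mathbb A^1}\longrightarrow \mathrm{Vect}^G_r(X(\C))
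\end{equation}
to the set of isomorphism classes of Real bundles of rank $r$. For affine $X$ the source is the set of isomorphism classes of projective modules of rank $r$ \cite{AHW1}. In general it classifies bundles on a Jouanolou device of $X$.

Asok, Fasel and Hopkins conjectured that the analogous map for a smooth \emph{complex} cellular variety is bijective \cite[Conjecture 5]{AFH2}. For evenly cellular complex varieties this is now a theorem of Asok, Bachmann and Hopkins \cite[Theorem 4]{ABH26}. Hill and Hopkins raised the question of other ground fields for the underlying program, and proved a topological theorem that its real version predicts \cite{HH}. The comparison results over $\R$ known to us are either stable \cite{KW,BGI} or concern small dimension or corank \cite{AFL,Ler}; see also \cite{Wan}.

The real problem has a feature that is absent over $\C$, because the Witt ring of $\R$ is infinite. For example, oriented rank two bundles on the split affine quadric of dimension five over $k$ are classified by $W(k)$ \cite{AF}. This group is $\Z/2$ for $k=\C$ and $\Z$ for $k=\R$. Towers built from motivic cohomology see only its $2$-adic completion.

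\subsection{Main results and outline of the paper}
We say that $X$ is \emph{of cellular type} if its motive is obtained by extensions and retracts from the motives
\[
\Z(w)[n]\quad(0\le 2w-n\le 3),\qquad M(\Spec\C)(w)[n]\quad(0\le 2w-n\le 1).
\]
By the Gysin triangle, this holds if $X$ has a filtration by closed subsets whose strata are real or complex affine spaces. Examples are split flag varieties, Weil restrictions of complex cellular varieties, and their Jouanolou devices. The split affine quadrics
\[
Q_{2n-1}=\{\textstyle\sum x_iy_i=1\},\qquad Q_{2n}=\{\textstyle\sum x_iy_i=z(1-z)\}
\]
are also of cellular type, being models of $S^{2n-1,n}$ and $S^{2n,n}$ \cite{ADF}.

\begin{theorem}\label{thm:main}
If $X$ is a smooth real variety of cellular type, then \eqref{eq:main} is bijective for every $r$.
\end{theorem}

The bound $3$ is optimal. Every algebraic bundle on $\mathbb G_m^4$ is trivial, whereas the reduced Real $K$-theory of its complex points contains $\Z$. Our second result is the real counterpart of Wood's question on polynomial maps of complex quadrics \cite{Woo}.

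\begin{theorem}\label{thm:wood}
Let $X$ be a smooth real affine variety of cellular type and let $m\ge1$. Every $G$-map $X(\C)\to Q_m(\C)$ is $G$-homotopic to a morphism $X\to Q_m$ defined over $\R$.
\end{theorem}

The third result needs no cellularity. It is a finite rank version of the comparison of algebraic and Real $K$-theory in \cite{KW}.

\begin{theorem}\label{thm:QL}
Let $X$ be any smooth real variety of dimension $d$. For $i\ge\max(2,d-1)$, the $i$th homotopy groups of the fibers of
\[
\Map(X,BGL_r)\to \Map^G(X(\C),BU(r))
\]
are uniquely divisible.
\end{theorem}

Our strategy comes from the work of R\"ondigs, Spitzweck and {\O}stv{\ae}r on the motivic sphere spectrum \cite{RSO}. They compute slices from a cosimplicial resolution, and recover what the slice tower misses from an arithmetic square. We carry this out for spaces, in three steps.
\begin{itemize}
\item[(1)] We construct an unstable slice tower and show that its layers can be computed from a cosimplicial resolution (Section \ref{sec:slices}).
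\item[(2)] We show that the $q$th layer of $BGL_r$ is a product of spaces $K(A(q),n)$ with $n\le 2q$ (Section \ref{sec:even} and the appendices).
\item[(3)] We show that the motivic and the equivariant towers fail to converge by the same amount (Section \ref{sec:conv}).
\end{itemize}
In Section \ref{sec:comparison} the theorems then reduce to comparing motivic and Bredon cohomology.

The main external input is the $\mathbb P^1$-Freudenthal theorem \cite{ABH}. Unstable slice and Whitehead towers appear in \cite{Pel,ABH}. The combination of \cite{BEO} with real \'etale homotopy theory in step (3) is borrowed from the proof of the Freudenthal theorem. Step (2) adapts the methods of Bousfield--Kan \cite{BK}, Miller \cite{Mill} and Priddy \cite{Pri}, and is related to the motivic lambda algebra \cite{BCQ}. It takes place over $\C$ and may overlap with \cite{ABH26}. We claim no novelty for the complex special cases of our theorems.

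We use the following notation.
\medskip

\begin{tabular}{l|l}
$k$ & $\R$ or $\C$\\
$\SH$, $\DM$ & motivic spectra over $k$, modules over motivic cohomology $H\Z$\\
$f_q$, $s_q$ & effective covers and slices\\
$\tM(Z)$, $\tM(Z;\Lambda)$ & reduced motive of a pointed space, with coefficients in $\Lambda$\\
$K(N)$ & the space $\Omega^\infty N$ of a motive $N$\\
$Z(\C)$, $Z(\R)$ & complex realization (a $G$-space if $k=\R$), real realization\\
$\rho$, $C\rho$ & the map $S^{0,0}\to S^{1,1}$ given by $-1$, and its cofiber
\end{tabular}
\medskip

\noindent An object is $n$-connective if its homotopy sheaves vanish below degree $n$. A map is $n$-connective if its fibers are.

\section{Unstable slices}\label{sec:slices}

\subsection{Weak cellularity}
The category $\Sigma^{a,b}\SH^\veff$ consists of the $b$-effective, $(a-b)$-connective spectra, and $f_q$ and $s_q$ preserve connectivity \cite[Proposition 4]{Bac1}. These functors commute with colimits and with the forgetful functor $\DM\to\SH$. Since $s_0(\mathbf 1)=H\Z$, slices are motives, and $s_qE\simeq s_q(H\Z\wedge E)$ if $E$ is $q$-effective; see \cite[\S2]{RSO}.

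Let $O(a,b)$ be the class of pointed motivic spaces generated under colimits and cofiber extensions by the spaces $S^{a,b}\wedge U_+$ with $U$ smooth. It contains $O(a+1,b)$ and $O(a+1,b+1)$. If $Z\in O(a,b)$, then $\Sigma^\infty Z\in\Sigma^{a,b}\SH^\veff$, the spaces $Z$ and $Z(\R)$ are $(a-b)$-connective, and $Z(\C)$ is $a$-connective. Put $\cO=O(4,2)$.

\begin{theorem}[Asok--Bachmann--Hopkins \cite{ABH}]\label{thm:ABH}
Let $b\ge2$ and $a-b\ge2$.
\begin{enumerate}
\item If $F\to E\to B$ is a fiber sequence with $F,B\in O(a,b)$, then $E\in O(a,b)$.
\item The functor $\Omega^\infty$ sends $\Sigma^{a,b}\SH^\veff$ into $O(a,b)$.
\item If $Z\in O(a,b)$, the fiber of $Z\to\Omega^\infty\Sigma^\infty Z$ lies in $O(c,2b)$, where $c=\min(2a-1,a+2b-1)$. In particular it lies in $O(a+2,b+1)$.
\end{enumerate}
\end{theorem}

Theorem 1 of \cite{ABH} states (3) for $Z\to\Omega^{2,1}\Sigma^{2,1}Z$. The form above follows by iteration, since $\Omega^{2,1}$ sends $O(a+2,b+1)$ into $O(a,b)$ by the looping estimates of that paper.

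\begin{lemma}\label{lem:bar}
Let $F\to E\to B$ be a fiber sequence of pointed motivic spaces with $B$ connected.
\begin{enumerate}
\item Its realization is a fiber sequence (of $G$-spaces if $k=\R$).
\item The fiber of $\tM(E)\to\tM(B)$ has a natural exhaustive ascending filtration with layers $\tM(F)\otimes\tM(\Omega B)^{\otimes j}[j]$, $j\ge0$.
\item If $B\in\cO$, then $\tM(\Omega B)$ is $1$-effective.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $E\simeq|F\times(\Omega B)^\bullet|$ and $B\simeq|(\Omega B)^\bullet|$. Realization preserves colimits and finite products, which gives (1). The skeletal filtration gives (2).

For (3), apply (2) to the path fibration. It filters $\tM(B)$ with layers $\tM(\Omega B)^{\otimes j}[j]$, $j\ge1$. The motive $T=s_0\tM(\Omega B)$ is $1$-connective; suppose it is $c$-connective. Since $s_0\tM(B)=0$, the motive $T[2]$ is built from the $s_0(T^{\otimes j})[j]$ with $j\ge2$. Hence $T$ is $2c$-connective. It follows that $T=0$.
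\end{proof}

\subsection{The slice tower}
For $Y\in\cO$ put $F_2Y=Y$, and define inductively
\[
\sigma_qY=s_q\tM(F_qY),\qquad F_{q+1}Y=\mathrm{fib}\bigl(F_qY\to K(\sigma_qY)\bigr).
\]
The next result shows that $F_qY$ is $q$-effective, so the map in this formula exists. We call $\sigma_qY$ the $q$th \emph{unstable slice}. The construction is functorial and commutes with base change from $\R$ to $\C$.

\begin{proposition}\label{prop:cover}
The space $F_qY$ lies in $O(q+2,q)$. For every $Z\in O(q+2,q)$, the map $\Map_*(Z,F_qY)\to\Map_*(Z,Y)$ is an equivalence.
\end{proposition}
\begin{proof}
Suppose $F=F_qY\in O(q+2,q)$. The map defining $F_{q+1}Y$ is the composite
\[
F\to\Omega^\infty\Sigma^\infty F\to\Omega^\infty s_q\Sigma^\infty F.
\]
The second map has fiber $\Omega^\infty f_{q+1}\Sigma^\infty F$. By Theorem \ref{thm:ABH}, the fibers of both maps lie in $O(q+3,q+1)$, and hence so does $F_{q+1}Y$. The last claim holds because $\Map_*(Z,K(\sigma_jY))\simeq\ast$ for $j<q$.
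\end{proof}

\begin{example}\label{ex:EM}
Let $N$ be a $2$-effective, $2$-connective motive. The universal property in Proposition \ref{prop:cover} gives $F_qK(N)=K(f_qN)$. The counit $\sigma_qK(N)\to s_qN$ induces a map of connected spaces under $K(f_qN)$ which is an equivalence on fibers. Hence it is an equivalence on $\Omega^\infty$. Both motives are effective and connective, so $\sigma_qK(N)\simeq s_qN$.
\end{example}

\begin{proposition}\label{prop:tower}
Let $F\to Y\to Y_1$ be a fiber sequence with $F\in\cO$, $Y_1$ connected, and $\tM(\Omega Y_1)$ $1$-effective. There is a tower of connected spaces $Y_q$ under $Y$ with fiber sequences
\[
Y_q\to Y_{q-1}\to K(\sigma_qF[1]),\qquad F_{q+1}F\to Y\to Y_q\qquad(q\ge2).
\]
\end{proposition}
\begin{proof}
Suppose that $Y\to Y_{q-1}$ has fiber $F_qF$ and that $\tM(\Omega Y_{q-1})$ is $1$-effective. By Lemma \ref{lem:bar}(2), the motive of the cofiber $Y_{q-1}/Y$ is $q$-effective, and $\Sigma F_qF\to Y_{q-1}/Y$ is an equivalence on $s_q\tM$. This gives a map $Y_{q-1}/Y\to K(\sigma_qF[1])$.

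Let $Y_q$ be the fiber of its restriction to $Y_{q-1}$. On fibers over $Y_{q-1}$, the resulting map $Y\to Y_q$ is the canonical map $F_qF\to K(\sigma_qF)$. So $Y\to Y_q$ has fiber $F_{q+1}F$. Finally, Lemma \ref{lem:bar}(2),(3) applied to $\Omega Y_q\to\Omega Y_{q-1}\to K(\sigma_qF)$ shows that $s_0\tM(\Omega Y_q)=0$.
\end{proof}

\subsection{Tate slices and descent}
Let $I$ be a small category and let $\Lambda$ be $\Z$ or $\F_p$. Let $\cN$ be a thick subcategory of the $I$-diagrams of effective motives with coefficients in $\Lambda$, closed under $\otimes$ and under all $s_a$. An $I$-diagram $Z$ of pointed spaces with $1$-effective motives is \emph{$w$-good} if $s_a\tM(Z;\Lambda)\in\cN$ for $a\le w$. It is \emph{good} if this holds for all $w$.

\begin{lemma}\label{lem:good}
Let $F\to E\to B$ be a fiber sequence of $I$-diagrams in $\cO$.
\begin{enumerate}
\item $B$ is $w$-good if and only if $\Omega B$ is.
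\item If $F$ and $B$ are $(w-1)$-good, then $s_w\tM(-;\Lambda)$ takes the sequence to an exact triangle in the Verdier quotient by $\cN$.
\item If two of $F,E,B$ are good, so is the third.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $M$ and $M'$ be $1$-effective, with all slices of degree less than $w$ in $\cN$. Then $s_w(M\otimes M')\in\cN$, since it has a finite filtration with layers $s_w(s_aM\otimes s_bM')$, where $a,b\ge1$ and $a+b\le w$.

Only finitely many layers in Lemma \ref{lem:bar}(2) contribute to $s_w$. Thus, if $\Omega B$ is $(w-1)$-good, then $s_w\tM(\Omega B;\Lambda)[1]\to s_w\tM(B;\Lambda)$ is invertible modulo $\cN$. This proves (1) by induction on $w$. In the situation of (2), all layers with $j\ge1$ vanish modulo $\cN$ after applying $s_w$, which proves (2). Part (3) follows from (2) by induction on $w$.
\end{proof}

Call a motive \emph{Tate} if it lies in the localizing subcategory generated by the $\Z(w)$, $w\ge0$. We use the following theorem \cite[Corollary 3.28]{Voe2}.

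\begin{theorem}[Voevodsky]\label{thm:Voe}
Let $A$ be a finitely generated abelian group, $\Lambda$ a field, and $n\ge2w>0$. Then $\tM(K(A(w)[n]);\Lambda)$ is a direct sum of motives $\Lambda(w')[n']$ with $n'\ge2w'\ge2w$.
\end{theorem}

\begin{proposition}\label{prop:Tate}
If $Y\in\cO$ has Tate motive, then $\sigma_qY\simeq A_q(Y)(q)$ for a unique complex of abelian groups $A_q(Y)$. This complex is $(q+2)$-connective and is unchanged by base change from $\R$ to $\C$.
\end{proposition}
\begin{proof}
Take $I=\ast$, $\Lambda=\Z$, and let $\cN$ consist of the Tate motives. The functor $A\mapsto A(q)$ identifies $D(\Z)$ with the Tate motives that are $q$-slices. So it suffices to show that each $F_qY$ is good. By induction and Lemma \ref{lem:good}(3), it suffices to show that $K(A(q))$ is good when $q\ge2$ and $A$ is $(q+2)$-connective.

By Theorem \ref{thm:Voe}, the motive of $K(\Z(q)[2q])$ is Tate rationally and modulo every prime, hence Tate. By Lemma \ref{lem:good}(1), $K(\Z(q)[n])$ is good for all $n\ge q+2$. Good spaces are closed under finite products and filtered colimits, and $A$ is the cone of a map between direct sums of such $\Z[n]$. Now apply Lemma \ref{lem:good}(3).
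\end{proof}

Fix a prime $p$ and consider the monad $T=K(\tM(-;\F_p))$ on $\cO$. For $Y\in\cO$, let $Y^\bullet$ be the augmented cosimplicial space with $Y^s=T^{s+1}Y$ for $s\ge-1$.

\begin{proposition}\label{prop:descent}
The map $\sigma_q(Y)/p\to\Tot\bigl(\sigma_q(Y^\bullet)/p\bigr)$ is an equivalence.
\end{proposition}
\begin{proof}
Take $I=\Delta_+$ and $\Lambda=\F_p$. Let $\cN$ be the thick subcategory generated by the split augmented cosimplicial objects that are uniformly bounded below. It is closed under $\otimes$ and the $s_a$, and consists of limit diagrams. So it suffices to show that $F_qY^\bullet$ is good for all $q$.

For $q=2$ this holds because $\tM(Y^\bullet;\F_p)$ is split. Suppose that $F_qY^\bullet$ is good, and put $N=\sigma_q(Y^\bullet)$. Then $N/p\in\cN$. By Lemma \ref{lem:good}(3), it remains to show that $K(N)$ is good.

Consider the uniformly bounded below diagrams $N'$ of $2$-effective integral motives such that $K(N'[m])$ is good for $m\gg0$. By Lemma \ref{lem:good}, they form a thick subcategory. It contains the split diagrams, since every functor preserves splittings. It therefore contains $f_2$ of the integral diagram underlying any object of $\cN$. In particular $K(N/p)$ is good.

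Now assume that $K(N)$ is $(w-1)$-good, and put $S=s_w\tM(K(N);\F_p)$. Multiplication by $p$ on $K(N)$ is the diagonal $K(N)\to K(N)^p$ followed by the sum. The reduced motive of $K(N)^p$ is the sum of $p$ copies of $\tM(K(N))$ and of higher tensor powers. The latter vanish modulo $\cN$ after applying $s_w(-\otimes\F_p)$. Hence, modulo $\cN$, multiplication by $p$ induces $p\cdot\mathrm{id}_S=0$.

By Lemma \ref{lem:good}(2) for $K(N)\to K(N)\to K(N/p)$, the same map is invertible modulo $\cN$. So $S\in\cN$, and $K(N)$ is $w$-good.
\end{proof}

\section{Slices of even spaces}\label{sec:even}

Call $Y\in\cO$ \emph{even} if $\tM(Y)$ is a direct sum of motives $\Z(w)[2w]$, with finitely many summands for each $w$. The spheres $S^{2m,m}$, $m\ge2$, are even. So is $BSL_r$. Indeed, its motivic cohomology is polynomial on $c_2,\dots,c_r$, and it lies in $\cO$ by the fiber sequences
\begin{equation}\label{eq:BSL}
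Q_{2j-1}\to BSL_{j-1}\to BSL_j
\end{equation}
and the bar construction: these give $SL_r\in O(3,2)$, because weak cellularity passes to extensions over a connected base \cite{ABH}.

\begin{theorem}\label{thm:bound}
If $Y$ is even, then $H_n(A_w(Y))$ is uniquely divisible for $n>2w$.
\end{theorem}
\begin{proof}
We may take $k=\C$. Fix $p$. We use the notation of the appendices: $h(Z)$ is the weight graded cohomology of $Z$, $Ih(Z)$ is its space of indecomposables, and $\cU$ is the category of operations on $Ih$.

By induction and Theorem \ref{thm:Voe}, we have $Y^s=K(N_s)$ for $s\ge0$, where $N_s$ is a sum of motives $\F_p(w)[n]$ with $n\ge2w\ge4$, finitely many for each $n$. By Theorem \ref{thm:weights}, $h(Y^s)$ is a free graded commutative algebra. The augmented simplicial algebra $h(Y^\bullet)$ is acyclic, because $\tM(Y^\bullet;\F_p)$ is split.

Consequently $Ih(Y^\bullet)$ computes the derived indecomposables of $h(Y)$. These can also be computed from the cotriple resolution of $h(Y)$, whose terms lie in bidegrees $(2w,w)$. So the homology of $Ih(Y^\bullet)$ lies in bidegrees $(2w,w)$.

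The simplicial $\cU$-module $Ih(Y^\bullet)$ is levelwise free. Let $V_\bullet=\F_p\otimes_\cU Ih(Y^\bullet)$ be its simplicial vector space of generators. There is a spectral sequence
\[
\Tor^\cU_a\bigl(\F_p,\pi_bIh(Y^\bullet)\bigr)\Longrightarrow\pi_{a+b}V_\bullet,
\]
and Proposition \ref{prop:Tor} gives
\begin{equation}\label{eq:vanish}
\pi_sV_\bullet^{n,w}=0\qquad\text{for }n-2w>s.
\end{equation}

The map $\sigma_wZ\to s_w\tM(Z;\F_p)$ defines a pairing of $H_n(A_w(Z))$ with $h^{n,w}(Z)$, natural for all pointed maps. Take $Z=K(N_s)$. By Example \ref{ex:EM}, $H_n(A_w(Z))$ is the multiplicity space of $\F_p(w)[n]$ in $N_s$. Each of its elements is represented by a map $S^{n,w}\to Z$, and pairing with it is pullback along that map. Such a pullback kills products and the images of Steenrod operations of positive degree. On the fundamental classes the pairing is perfect. So the cosimplicial group $H_n(A_w(Y^\bullet))$ is dual to $V^{n,w}_\bullet$.

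By \eqref{eq:vanish}, the $E_2$-page of the spectral sequence of $\Tot A_w(Y^\bullet)$ vanishes in all total degrees $n-s>2w$. Hence $\Tot A_w(Y^\bullet)$ has no homology above degree $2w$. By Proposition \ref{prop:descent}, $p$ is invertible on the fiber of $A_w(Y)\to\Tot A_w(Y^\bullet)$. This fiber has the same homology as $A_w(Y)$ above degree $2w$. As $p$ was arbitrary, the theorem follows.
\end{proof}

\begin{corollary}\label{cor:slices}
Let $Y$ be $BSL_r$, or $S^{2m,m}$ with $m\ge2$.
\begin{enumerate}
\item $H_n(A_q(Y))=0$ for $n>2q$.
\item $H_n(A_q(Y))$ is torsion for $n<2q-1$. If $Y=BSL_r$, it is also torsion for $n=2q-1$.
\item For $q\gg0$, the homotopy sheaves of $(F_qY)_\C$ are torsion.
\end{enumerate}
\end{corollary}
\begin{proof}
Work over $\C$. A rational equivalence of simply connected spaces is an equivalence on rational motives. By induction on $q$ and the five lemma, a rational equivalence in $\cO$ therefore induces rational equivalences on $\sigma_q$ and $F_q$.

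By \cite{AFH1}, the map $Q_{2j-1}\to K(\Z(j)[2j-1])$ is a rational equivalence, and $S^{2m,m}$ is rationally equivalent to the fiber $W$ of the squaring map $K(\Z(m)[2m])\to K(\Z(2m)[4m])$. The first fact and \eqref{eq:BSL} show that the Chern classes give a rational equivalence $BSL_r\to\prod_{j=2}^rK(\Z(j)[2j])$. The slices and covers of this product are given by Example \ref{ex:EM}.

By Proposition \ref{prop:cover} and Lemma \ref{lem:bar}(2), the nonzero slices of $W$ are $\Z(m)[2m]$ and $\Z(2m)[4m-1]$, and $F_qW\simeq\ast$ for $q>2m$. This proves (2) and (3). It also shows that the groups in (1) are torsion, so they vanish by Theorem \ref{thm:bound}.
\end{proof}

\section{Convergence of the slice tower}\label{sec:conv}

From now on $k=\R$. For a motivic space $Z$ define sheaves on smooth schemes by
\[
\cB Z(U)=\Map^G(U(\C),Z(\C)),\qquad \cR Z(U)=\Map(U(\R),Z(\R)).
\]
There are natural maps $Z\to\cB Z\to\cR Z$. By Lemma \ref{lem:bar}(1), $\cB$ and $\cR$ preserve fiber sequences with connected base. Fix a smooth variety $X$ of dimension $d$, and let $X_{\mathrm{Nis}}$ be its small Nisnevich site. Throughout this section $q\ge2d+2$.

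We need two known results. By \cite{Bac2}, real realization $\mathrm{Re}_\R$ identifies $\SH(\R)[\rho^{-1}]$ with the category of spectra. Thus $E[\rho^{-1}](U)$ is the spectrum of maps from $U(\R)_+$ to $\mathrm{Re}_\R E$. By \cite[\S5]{BEO}, extending \cite{Lev}, if $E$ is bounded below and is killed by powers of $\rho$ and of a prime $p$, then the slice filtration on $\pi_iE(L)$ is separated for every finitely generated field $L/\R$.

\subsection{The stable estimate}
\begin{lemma}\label{lem:stable}
Let $E\in\Sigma^{q+2,q}\SH^\veff$ with $E_\C\otimes\Q=0$. Then $E\to E[\rho^{-1}]$ is $(q-d)$-connective on $X_{\mathrm{Nis}}$.
\end{lemma}
\begin{proof}
The cofiber is built from the spectra $\Sigma^{j,j}E\wedge C\rho$, $j\ge0$, and each $\Sigma^{j,j}E$ satisfies the hypotheses. Homotopy sheaves inject into their generic stalks \cite{Mor}. So it suffices to show that $\pi_i(E\wedge C\rho)(L)=0$ for $i\le q-d$, when $L/\R$ is finitely generated of transcendence degree at most $d$.

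These groups are torsion. Indeed, $\rho$ is invertible on the minus part of $\SH_\Q$, and restriction to $\C$ is faithful on the plus part, by transfer. It is therefore enough to prove that, for every prime $p$ and \emph{every} $E\in\Sigma^{q+2,q}\SH^\veff$,
\begin{equation}\label{eq:modp}
\pi_i(E\wedge C\rho/p)(L)=0\qquad\text{for }i<q+2-d.
\end{equation}
The class of $E$ satisfying \eqref{eq:modp} is closed under colimits and extensions.

First let $E=M(V)(v)[v+2]$, with $V$ smooth projective of dimension $n$ and $v\ge q$. By duality, the group in \eqref{eq:modp} is the hypercohomology in degree $2n+v+2-i$ of $V_L$ with coefficients in the cone of
\[
\rho\colon\F_p(b)\to\F_p(b+1)[1],\qquad b=n+v.
\]
By the Beilinson--Lichtenbaum theorem \cite{Voe3}, $\F_p(b)$ is the truncation in degrees at most $b$ of the corresponding \'etale complex. For $U\subset V_L$ affine, $U_\C$ has \'etale cohomological dimension at most $n+d$. So for $t>n+d$, the Zariski sheaves $\mathcal H^t$ of \'etale cohomology vanish if $p$ is odd, and $\rho\colon\mathcal H^t\to\mathcal H^{t+1}$ is bijective if $p=2$. In both cases the cone has no cohomology sheaves above degree $n+d$. It has no hypercohomology above degree $2n+d$, which gives \eqref{eq:modp}.

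By resolution of singularities, Gysin triangles and induction on dimension, these motives generate all $q$-effective, $2$-connective motives under colimits and extensions. Hence \eqref{eq:modp} holds for all such motives.

For general $E$ it therefore holds for the slices $s_wE$, $w\ge q$. So in the range of \eqref{eq:modp}, every class lifts to $f_w(E)\wedge C\rho/p$ for every $w$. That spectrum is $w$-effective, so the class lies in every step of the slice filtration of $E\wedge C\rho/p$. By separatedness it is zero.
\end{proof}

\subsection{The unstable estimate}
We use the following observation twice. Let $F'\to F\to Z$ be a fiber sequence with $Z$ connected. The map $F\to Z\times_{\cR Z}\cR F$ lies over $Z$, and its pullback along the cover $\ast\to Z$ is $F'\to\cR F'$. So these two maps have the same connectivity on $X_{\mathrm{Nis}}$. The same holds for $\cB$.

\begin{proposition}\label{prop:unstable}
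Let $F\in O(q+2,q)$, and suppose that $F_\C$ has torsion homotopy sheaves. Then on $X_{\mathrm{Nis}}$ the map $F\to\cR F$ is $(q-d)$-connective, and $F\to\cB F$ is $(q-2d)$-connective.
\end{proposition}
\begin{proof}
Put $E=\Sigma^\infty F$ and $Z=\Omega^\infty E$. Then $E_\C\otimes\Q=0$. We first show that $Z\to\cR Z$ is $(q-d)$-connective.

Let $Z'=\Omega^\infty\Sigma^{q,0}E$. By Theorem \ref{thm:ABH}(3), the map $\Sigma^qF(\R)\to Z'(\R)$ is $(2q+1)$-connective. By the classical Freudenthal theorem, its composite with $Z'(\R)\to\Omega^\infty\Sigma^q\mathrm{Re}_\R E$ is $(2q+3)$-connective. So the latter map is $(2q+1)$-connective. Looping $q$ times, $Z(\R)\to\Omega^\infty\mathrm{Re}_\R E$ is $(q+1)$-connective. Thus in
\[
Z\to\cR Z\to\Omega^\infty E[\rho^{-1}]
\]
the second map is $(q+1-d)$-connective on $X_{\mathrm{Nis}}$. The composite is $(q-d)$-connective by Lemma \ref{lem:stable}. Hence so is the first map.

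Now put $F^{(0)}=F$, and let $F^{(j+1)}$ be the fiber of $F^{(j)}\to\Omega^\infty\Sigma^\infty F^{(j)}$. By induction, $F^{(j)}$ lies in $O(q+2+j,q)$ and has torsion homotopy sheaves over $\C$. By the previous paragraph and the observation above, the claim for $F^{(j+1)}\to\cR F^{(j+1)}$ implies the claim for $F^{(j)}\to\cR F^{(j)}$. For $j\gg0$ the claim is trivial, since $F^{(j)}$ and $F^{(j)}(\R)$ are $(j+2)$-connective. This proves the first assertion.

For $U$ \'etale over $X$, the $G$-space $U(\C)$ is obtained from $U(\R)$ by attaching free cells of dimension at most $2d$. Since $F(\C)$ is $(q+2)$-connective, $\cB F\to\cR F$ is $(q+2-2d)$-connective on $X_{\mathrm{Nis}}$. The second assertion follows.
\end{proof}

We apply Proposition \ref{prop:tower} in two cases. For $Y=BGL_r$ take $F=BSL_r$, $Y_1=B\mathbb G_m$ and $A_1=\Z[2]$. For $Y=S^{2m,m}$, $m\ge2$, take $F=Y$, $Y_1=\ast$ and $A_1=0$. In both cases put $Y_0=\ast$ and $A_j=A_j(F)$ for $j\ge2$. We obtain fiber sequences
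\begin{equation}\label{eq:layers}
Y_j\to Y_{j-1}\to K(A_j(j)[1])\qquad(j\ge1).
\end{equation}

\begin{theorem}\label{thm:conv}
For these $Y$ and all $q\gg0$, the following square is $(q-3d)$-cartesian:
\[
\begin{array}{ccc}
Y(X)&\longrightarrow&\cB Y(X)\\
\downarrow&&\downarrow\\
Y_q(X)&\longrightarrow&\cB Y_q(X).
\end{array}
\]
\end{theorem}
\begin{proof}
By Corollary \ref{cor:slices}(3), Proposition \ref{prop:unstable} applies to the fiber of $Y\to Y_q$. Hence $Y\to Y_q\times_{\cB Y_q}\cB Y$ is $(q-2d)$-connective on $X_{\mathrm{Nis}}$. This site has homotopy dimension at most $d$.
\end{proof}

\section{Vector bundles and polynomial maps}\label{sec:comparison}

\subsection{Comparison with Bredon cohomology}
Let $\sigma$ be the sign representation. Equivariant realization takes $H\Z$ to $H\underline\Z$, and takes $K(\Z(q)[2q])$ to the equivariant Eilenberg--MacLane space $K(\underline\Z,q+q\sigma)$. This is the Dold--Thom theorem; see \cite[\S4.4]{HO} and \cite[\S3.4]{Voe2}. By looping, delooping, and taking sums and cones, $K(A(q))$ realizes to $\Omega^\infty\Sigma^{q\sigma-q}H\underline A$ for every $(q+1)$-connective complex $A$.

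Let $D^q(X)$ be the cone of the realization map on cochains that induces
\[
H^i(X,\Z(q))\to H_G^{i-q+q\sigma}(X(\C);\underline\Z).
\]
It is an exact functor of $M(X)$. With coefficients in $A$, the cone is $D^q(X)\otimes A$.

\begin{lemma}\label{lem:BL}
Let $X$ be smooth of dimension $d$, let $p$ be a prime and let $q\ge0$. The complex $D^q(X)/p$ has no cohomology in degrees at most $q$, and it is zero if $q\ge d$.
\end{lemma}
\begin{proof}
The first claim is the equivariant form of the Beilinson--Lichtenbaum theorem \cite[\S4.4]{HO}. Let $q\ge d$. For $p$ odd, Bredon cohomology agrees with \'etale cohomology, and $\mathcal H^t=0$ on $X$ for $t>d$. This gives the second claim.

For $p=2$, the map $\rho\colon\mathcal H^t\to\mathcal H^{t+1}$ is bijective for $t>d$. So the cone of $\rho$ from weight $q$ to weight $q+1$ is the same in motivic and \'etale cohomology, namely the shifted mod $2$ cohomology of $X(\C)$. This is also its cone in Bredon cohomology. Hence $\rho\colon D^q(X)/2\to D^{q+1}(X)/2[1]$ is an equivalence for all $q\ge d$. The colimit along $\rho$ is zero by \cite{Bac2}, since $\mathrm{Re}_\R$ is the geometric fixed point spectrum of equivariant realization.
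\end{proof}

\begin{lemma}\label{lem:cell}
Let $X$ be of cellular type and let $A$ be an abelian group. Then $H^i(D^q(X)\otimes A)=0$ for $i=2q-1$ and $i=2q$. If $A$ is torsion, the group vanishes for all $i\le2q$.
\end{lemma}
\begin{proof}
We may replace $M(X)$ by a generator $M(P)(w)[n]$, where $P$ is $\Spec\R$ or $\Spec\C$. Put $m=q-w$. The complex in question is then $D^m(P)[-n]\otimes A$.

If $m=0$, it is zero. If $m>0$, then $D^m(P)$ is rational by Lemma \ref{lem:BL}, so the complex vanishes for torsion $A$. Motivic cohomology of $P$ in weight $m$ lies in degrees at most $m$, and rational Bredon cohomology of $P$ lies in degree $0$. So for any $A$ the complex lies in degrees at most $n+m-1\le2q-m-1\le2q-2$.

If $m<0$, motivic cohomology vanishes. For $P=\Spec\C$ the complex is $A$ in degree $n\ge2w-1\ge2q+1$. For $P=\Spec\R$ we have
\[
H^i(D^m(P)\otimes A)=\widetilde H^{i+|m|}(S^{|m|\sigma}/G;A),\qquad S^{|m|\sigma}/G=\Sigma\R\mathrm P^{|m|-1}.
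\]
This vanishes unless $m\le-2$ and $i\ge m+2$. The complex therefore lies in degrees at least $n+m+2\ge2q-m-1\ge2q+1$.
\end{proof}

\subsection{Proofs of the main theorems}
Fix a point of $\cB Y(X)$, with $Y$ as in Theorem \ref{thm:conv}. Let $\Phi$ and $\Phi_q$ be the fibers of $Y(X)\to\cB Y(X)$ and $Y_q(X)\to\cB Y_q(X)$ over this point and its image. Put $\mathcal D_q=D^q(X)\otimes A_q$. By \eqref{eq:layers} and Lemma \ref{lem:bar}(1), there are fiber sequences
\begin{equation}\label{eq:Phi}
\Phi_q\to\Phi_{q-1}\to\Omega^\infty\mathcal D_q,\qquad\Phi_0\simeq\ast.
\end{equation}
By Theorem \ref{thm:conv}, the map $\Phi\to\Phi_q$ is $(q-3d)$-connective for $q\gg0$. Since $A_q$ is the sum of its shifted homology groups,
\begin{equation}\label{eq:piD}
\pi_j\mathcal D_q=\bigoplus_nH^{n-j}\bigl(D^q(X)\otimes H_n(A_q)\bigr).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $Y=BGL_r$. Its realization $BU(r)$ classifies Real bundles of rank $r$. By Corollary \ref{cor:slices}, only $n\le2q$ occurs in \eqref{eq:piD}, and $H_n(A_q)$ is torsion for $n<2q$. Lemma \ref{lem:cell} gives $\pi_0\mathcal D_q=\pi_1\mathcal D_q=0$.

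By \eqref{eq:Phi}, every $\Phi_q$ is nonempty and connected, and hence so is $\Phi$. Thus all fibers of $Y(X)\to\cB Y(X)$ are nonempty and connected, and \eqref{eq:main} is bijective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:wood}]
Every $\mathbb A^1$-homotopy class of maps from a smooth affine scheme to $Q_m$ contains a morphism \cite[\S4.2]{AHW2}. So it suffices to show that the fibers of $Q_m(X)\to\cB Q_m(X)$ are nonempty, where $Q_m$ now denotes the associated motivic space.

If $m\ge4$ is even, then $Q_m$ is one of our spheres $Y$. Corollary \ref{cor:slices} and Lemma \ref{lem:cell} give $\pi_0\mathcal D_q=0$. By \eqref{eq:Phi}, $\Phi$ is nonempty.

In the remaining cases there is a fiber sequence
\[
Q_{2n-1}\to BGL_{n-1}\to BGL_n\qquad\text{or}\qquad Q_2\to BGL_1\times BGL_1\to BGL_2.
\]
By the previous proof, each fiber for $Q_m$ is the fiber of a map between nonempty connected spaces. It is therefore nonempty.
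\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:QL}]
Let $Y=BGL_r$. The complex $A_q$ has no homology above degree $2q$. By Lemma \ref{lem:BL}, $\pi_j(\mathcal D_q/p)=0$ for $j>q$, and $\mathcal D_q/p=0$ for $q\ge d$. So for all $q$, the group $\pi_j\mathcal D_q$ is divisible for $j\ge d$ and torsion free for $j\ge d-1$.

For $i\ge\max(2,d-1)$, consider the exact sequence
\[
\pi_{i+1}\Phi_{q-1}\to\pi_{i+1}\mathcal D_q\to\pi_i\Phi_q\to\pi_i\Phi_{q-1}\to\pi_i\mathcal D_q.
\]
By induction on $q$, it shows that $\pi_i\Phi_q$ is a $\Q$-vector space. Finally, $\pi_i\Phi=\pi_i\Phi_q$ for $q\gg0$.
\end{proof}

\appendix
\section{Weights in the cohomology of Eilenberg--MacLane spaces}

In the appendices $k=\C$, and cohomology is reduced and has coefficients in $\F_p$. For a pointed motivic space $Z$, let $W_wH^n(Z(\C))$ be the image of the motivic cohomology group $H^{n,w}(Z)$. Since $H^{*,*}(\C)=\F_p[\tau]$ and $\tau$ realizes to a unit, this is an increasing multiplicative filtration.

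Suppose that $\tM(Z;\F_p)$ is a sum of motives $\F_p(w)[n]$, finitely many for each $n$. Then there is a natural identification
\[
h^{n,w}(Z):=\mathrm{gr}^W_wH^n(Z(\C))=\mathrm{Hom}\bigl(s_w\tM(Z;\F_p),\F_p(w)[n]\bigr),
\]
and $h$ satisfies the K\"unneth formula. By Theorem \ref{thm:Voe}, this applies to $K(\F_p(w)[n])$ for $n\ge2w>0$, whose realization is $K(\F_p,n)$.

A \emph{letter} is an operation $\theta=\beta^\epsilon P^j$ with $\epsilon\in\{0,1\}$ and $(\epsilon,j)\ne(0,0)$. For $p=2$ this means $Sq^{2j+\epsilon}$. We let $\theta$ act on bidegrees by
\begin{equation}\label{eq:rule}
(n,w)\longmapsto\bigl(n+|\theta|,\;w+(p-1)\min(j,w)\bigr).
\end{equation}
A word $\theta_s\cdots\theta_1$ starting at $(n,w)$ thus has a \emph{formal weight}, which is strictly increasing in $w$. The word is \emph{admissible} if $j_{i+1}\ge pj_i+\epsilon_i$ for all $i$. It is a \emph{path} if each letter, applied in degree $n'$, satisfies $2j<n'$ for $p$ odd, or $2j+\epsilon<n'$ for $p=2$.

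By Cartan and Serre, $H^*(K(\F_p,n))$ is the free graded commutative algebra on the classes $\theta\iota$, where $\theta$ runs over admissible paths. For $p=2$, free means polynomial.

\begin{lemma}\label{lem:ops}
For every $Z$, the letter $\beta^\epsilon P^j$ maps $W_w$ into $W_{w+(p-1)\min(j,w)}$.
\end{lemma}
\begin{proof}
Voevodsky's operations \cite{Voe1} realize to the topological ones \cite[\S3.4]{Voe2}. This gives the bound $w+(p-1)j$.

For the bound $pw$, let $\mathcal C$ be the Nisnevich sheaf of $E_\infty$-algebras $U\mapsto C^*(U(\C);\F_p)$. By \cite{Voe3}, $\F_p(w)\simeq\tau^{\le w}\mathcal C$. The complex $(\tau^{\le w}\mathcal C)^{\otimes p}_{h\Sigma_p}$ has no cohomology sheaves above degree $pw$. So its multiplication map to $\mathcal C$, which defines the operations $\beta^\epsilon P^j$, lifts to $\tau^{\le pw}\mathcal C$.
\end{proof}

\begin{theorem}\label{thm:weights}
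Let $n\ge2w>0$ and $K=K(\F_p(w)[n])$. Then $h(K)$ is the free graded commutative algebra on the classes $\theta\iota$, where $\theta$ runs over the admissible paths from $(n,w)$ and $\theta\iota$ is placed in its formal weight.
\end{theorem}
\begin{proof}
By Lemma \ref{lem:ops}, the free algebra maps to $h(K)$. This is a map of connected Hopf algebras, with primitive generators. Both sides have the same finite dimension in each topological degree, so it suffices to prove injectivity on primitives.

The primitives are spanned by the generators and the iterated $p$th powers of the polynomial generators. Since $n\ge2w$, the rule \eqref{eq:rule} multiplies the weight by $p$ under a $p$th power. So the primitives map to the classes $\theta\iota$, with $\theta$ admissible of excess at most $n$, each in its formal weight. We show that these are linearly independent in $h(K)$.

Write such a word as $\theta=\beta^{\epsilon_0}P^{s_1}\beta^{\epsilon_1}\cdots P^{s_t}\beta^{\epsilon_t}$. Put $s_{t+1}=0$ and $r_i=s_i-ps_{i+1}-\epsilon_i\ge0$. The excess is $e=2\sum r_i+\sum\epsilon_i$. Let
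\[
\omega(\theta)=\tau_0^{\epsilon_0}\xi_1^{r_1}\tau_1^{\epsilon_1}\cdots\xi_t^{r_t}\tau_t^{\epsilon_t}
\]
in the dual Steenrod algebra. For $p=2$ read $\tau_i=\zeta_{i+1}$ and $\xi_i=\zeta_i^2$. The matrix $\langle\theta',\omega(\theta)\rangle$ is triangular with diagonal entries $\pm1$ \cite[Lemma 8]{Miln}. Given a nontrivial linear combination of words of the same degree and formal weight, we can therefore choose a word $\theta$ in it such that $\omega(\theta)$ pairs trivially with all the others.

We construct a test class for $\theta$. Let $u$ and $v$ be the usual classes of degrees $1$ and $2$ on $B\Z/p$, and write $v$ also for the generator on $\C\mathrm P^\infty$. Take the following \emph{slots}, each with a class, a target and a level:
\begin{itemize}
\item for each $i\ge1$, $r_i$ slots with class $v$, target $v^{p^i}$ and level $i$;
\item for each $i\ge0$ with $\epsilon_i=1$, one slot with class $u$, target $v^{p^i}$ and level $i$;
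\item $n-e$ slots with class $u$, target $u$ and level $0$.
\end{itemize}
The degrees of the classes add up to $n$, so there are at least $n/2\ge w$ slots. Mark $w$ slots of highest level. To a marked slot assign $\mathbb P^\infty$ or the geometric classifying space $B\mu_p$, according to whether its class is $v$ or $u$. To an unmarked slot assign the constant motivic space $\C\mathrm P^\infty$ or $B\Z/p$. Let $Z$ be the product of these spaces.

By \cite[\S6]{Voe1}, the monomials form a basis of $H^*(Z(\C))$ adapted to $W$. The classes $u,v$ have weight $1$ in marked slots and weight $0$ in unmarked slots. The product $x$ of the classes lies in $W_wH^n$, so it is the pullback of $\iota$ along a map $Z\to K$. Let $y$ be the product of the targets. By Milnor's coaction formulas, the coefficient of $y$ in $\theta'x$ is $\pm\langle\theta',\omega(\theta)\rangle$. It remains to show that the weight of $y$ is the formal weight of $\theta$.

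Write $l$ for the level of a slot, and put $w_i=\sum_{\text{marked}}p^{\max(l-i,0)}$. Then $w_t=w$, and $w_0$ is the weight of $y$. For $i\ge1$ we have
\[
s_i=\sum_{l\ge i}p^{l-i},\qquad w_{i-1}-w_i=(p-1)\sum_{\text{marked},\ l\ge i}p^{l-i}.
\]
Either every slot of level at least $i$ is marked, or every marked slot has level at least $i$. In both cases the last sum is $\min(s_i,w_i)$. This is the rule \eqref{eq:rule}, as required.
\end{proof}

\section{Tor groups for unstable operations}

Let $N$ be a sum of motives $\F_p(w)[n]$ with $n\ge2w\ge4$, finitely many for each $n$. Write $Ih(K(N))$ for the indecomposables of $h(K(N))$. By Theorem \ref{thm:weights}, this is the associated graded of the indecomposables of $H^*(K(N)(\C))$ for the quotient filtration. By Lemma \ref{lem:ops}, letters act on it according to \eqref{eq:rule}.

Define an $\F_p$-linear category $\cU$ whose objects are the pairs $(n,w)$ with $n\ge2w\ge4$, by
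\[
\cU\bigl((n,w),(n',w')\bigr)=Ih^{n',w'}\bigl(K(\F_p(w)[n])\bigr).
\]
This space has as a basis the admissible paths from $(n,w)$ to $(n',w')$, and composition is given by their action. Then $Ih(K(N))$ is the free $\cU$-module on the fundamental classes. Every pointed map $K(N)\to K(N')$ induces a $\cU$-linear map. We write $\F_p$ for the quotient of $\cU$ by the nonempty paths.

\begin{proposition}\label{prop:Tor}
Let $L$ be a $\cU$-module concentrated in bidegrees $(2w,w)$. Then $\Tor^\cU_s(\F_p,L)$ is concentrated in bidegrees $(n',w')$ with $n'-2w'\le s$.
\end{proposition}
\begin{proof}
Filtering $L$ by degree, we may assume that it is one-dimensional, in bidegree $(2w,w)$. The normalized bar complex then has a basis of symbols $[a_s|\cdots|a_1]$. Here the $a_i$ are composable nonempty admissible paths, and $a_1$ starts at $(2w,w)$.

Define the moment of a word $\theta_t\cdots\theta_1$ to be $\sum_{i=1}^t(|\theta_1|+\dots+|\theta_i|)$. The Adem relations express an inadmissible pair $\theta_{i+1}\theta_i$ in terms of single letters and of pairs whose right letter has smaller degree. So they lower the moment of any word containing the pair. In $\cU$, an inadmissible path is therefore a combination of admissible paths of smaller moment. Indeed, admissible words that are not paths vanish on indecomposables, and terms of a different formal weight drop out by Lemma \ref{lem:ops} and Theorem \ref{thm:weights}.

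Filter the bar complex by the moment of the concatenated word. On the associated graded, the differential only removes bars at admissible junctions. So the associated graded is a sum, over all paths, of tensor products of acyclic two-term complexes, with one factor for each admissible junction. Hence $\Tor_s$ is a subquotient of the span of the paths of length $s$ with no admissible junction.

For such a path $j_{i+1}\le pj_i$ for all $i$. Let $w=w_0,w_1,\dots$ be its successive weights. We have $j_1<w_0$, because the path starts in degree $2w$. If $j_i<w_{i-1}$, then
\[
w_i=w_{i-1}+(p-1)j_i>pj_i\ge j_{i+1}.
\]
So the $i$th letter always adds $(p-1)j_i$ to the weight and $2(p-1)j_i+\epsilon_i$ to the degree. The path ends in a bidegree with $n'-2w'=\sum\epsilon_i\le s$.
\end{proof}

\end{document}
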